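\documentclass[leqno,a4paper,12pt]{article}
\usepackage{amsmath,amssymb}

\newtheorem{Thm}{Theorem}[section]
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Cor}[Thm]{Corollary}
\newtheorem{Var}[Thm]{Variant}
\newtheorem{Rem}[Thm]{Remark}
\newenvironment{Proof}{{\it Proof.}\quad}{\hfill{\bf q.e.d.}\par\medskip}

\newcommand{\BA}{\mathbb{A}}
\newcommand{\BC}{\mathbb{C}}
\newcommand{\BQ}{\mathbb{Q}}
\newcommand{\BR}{\mathbb{R}}
\newcommand{\BT}{\mathbb{T}}
\newcommand{\BV}{\mathbb{V}}
\newcommand{\Qb}{\overline{\mathbb{Q}}}
\newcommand{\CA}{\mathcal{A}}
\newcommand{\Ab}{\overline{\mathcal{A}}}
\newcommand{\CF}{\mathcal{F}}
\newcommand{\CH}{\mathcal{H}}
\newcommand{\CR}{\mathcal{R}}
\newcommand{\CW}{\mathcal{W}}
\newcommand{\CZ}{\mathcal{Z}}
\newcommand{\bH}{\mathbf{H}}
\newcommand{\Fm}{\mathfrak{m}}
\newcommand{\Mot}{\mathsf{M}}
\newcommand{\half}{\tfrac12}
\newcommand{\GL}{\mathrm{GL}}
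\newcommand{\SO}{\mathrm{SO}}
\newcommand{\GSp}{\mathrm{GSp}}
\newcommand{\Fl}{\mathrm{Fl}}
\newcommand{\Bun}{\mathrm{Bun}}
\newcommand{\Igs}{\mathrm{Igs}}
\newcommand{\Chow}{\mathrm{CH}}
\newcommand{\Fil}{\mathrm{Fil}}
\newcommand{\St}{\mathrm{St}}
\newcommand{\fin}{\mathrm{fin}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Jac}{Jac}
\DeclareMathOperator{\res}{res}
\DeclareMathOperator{\cl}{cl}
\DeclareMathOperator{\pr}{pr}

\begin{document}

\title{Boundary cycles on orthogonal Shimura varieties and central
derivatives of Rankin--Selberg $L$-functions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\noindent{\footnotesize Math.\ Subj.\ Class.\ numbers:
14 G 35 (11 F 67, 11 G 18, 11 G 40, 14 C 25, 19 F 27).}

\setcounter{section}{-1}
\section{Introduction}

Let $f$ be a newform of even weight $k$ and trivial character, without
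complex multiplication. Let $V_0$ be a positive definite quadratic space of
dimension $2m\ge2$ over $\BQ$, and $\pi$ an irreducible automorphic
representation of $\SO(V_0)$, tempered at all finite places. The levels of
$f$ and $\pi$ are arbitrary. The \emph{Rankin--Selberg $L$-function}
\[
L(s,f\times\pi)
\]
has degree $4m$, and is expected to belong to a motive of weight $-1$. If it
vanishes at the centre $s=\half$, then the conjecture of Beilinson and Bloch
(\cite{Be}, \cite{Bl}) asks for a homologically trivial algebraic cycle of
infinite order. We shall find such a cycle in the \emph{boundary} of a Shimura
variety $X$ of orthogonal type and of signature $(2m+2,2)$.

Two conditions occur. Write $(\lambda_1,\dots,\lambda_m)$ for the
infinitesimal character of $\pi_\infty$. Throughout, we assume:
\begin{enumerate}
\item[$(+)$] None of the integers $|\lambda_i|$ is equal to $k/2$ or to
$k/2-1$.
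\end{enumerate}
This says that the motive has no Hodge type $(-1,0)$. The relative position
of the weights is otherwise free. Next, for a prime $p$, let $\rho_{f,p}$ be
the Weil--Deligne representation of $f$, normalized to have weight $0$, and
$\rho_{\pi,p}$ the semisimple $L$-parameter of $\pi_p$, of dimension $2m$.
Call $p$ \emph{exceptional} if an irreducible quotient of
$\rho_{f,p}(-\half)$ occurs in $\rho_{\pi,p}$. Such a quotient has weight
$1$ or $2$. Hence $p$ is not exceptional if $\rho_{\pi,p}$ is bounded, i.e.,
if $\pi$ has potentially good reduction at $p$, whatever the conductors of
$f$ and $\pi$ may be.

Assume that $L(\half,f\times\pi)=0$. Let $Y$ be the product of a toroidal
compactification of a Kuga family over $X$ and the Kuga--Sato variety of $f$.
We construct homologically trivial cycles $z$ and $z'$ on $Y$, defined over
$\BQ$, which lie over disjoint sets of modular curves in the boundary of $X$.
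Our main result has a Hodge theoretic half (\ref{2F}) and an $\ell$-adic half
(\ref{3E}):
\begin{itemize}
\item[(a)] \emph{The archimedean height pairing of $z$ and $z'$ is a non-zero
multiple of $L'(\half,f\times\pi)/L(\tfrac32,f\times\pi)$, the factor being a
product of local terms.}
\item[(b)] \emph{If $L'(\half,f\times\pi)\ne0$ and no prime is exceptional,
then $z$ has infinite order in the Chow group of $Y$.}
\end{itemize}
In the absence of exceptional primes, (a) computes Beilinson's global height
as soon as the latter is defined (\ref{3F}). For $m=2$, one obtains cycles for
\emph{triple products} of modular forms, in unbalanced as well as in balanced
weights (\ref{3H}).

For $m=1$, results of this type go back to Gross and Zagier \cite{GZ} and to
S.~Zhang \cite{ZhS}; general weights are treated by Liu \cite{Liu}. For triple
products, the diagonal cycle is available in balanced weights only, and its
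height is studied in \cite{YZZ}. Li and Liu \cite{LL} use special cycles to
treat standard $L$-functions of unitary groups, in minimal weight, over
totally real fields other than $\BQ$, and under restrictions on the
ramification. For unbalanced triple products of non-CM forms, and for general
$\pi$ with $m\ge3$, we know of no earlier construction of a cycle.

The idea that a central zero produces a mixed motive in Eisenstein cohomology,
and that the derivative in the constant term should be a height, is due to
Harder \cite{Har}. Bajpai and Cavicchi \cite{BC} develop it for Picard
surfaces, where they obtain candidate extensions and a criterion for their
non-triviality. Representations of the same kind are deformed $p$-adically in
\cite{BCh} and \cite{SU}; this gives Selmer classes, but no cycles. Our
control of the boundary rests on the degeneration formulae of Pink \cite{P2},
Wildeshaus \cite{W}, and Burgos and Wildeshaus \cite{BuW}. The description of
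heights by mixed realizations is taken from \cite{Be}, \cite{Hai} and
\cite{Sl2}.

The proof of (b) runs as follows. If $z$ is rationally trivial, then the
archimedean height equals $\log|u|$ for some $u\in\BQ^*\otimes\Qb$, and the
valuation of $u$ at $p$ is a matrix coefficient of the monodromy operator at
$p$. We have to show that it vanishes. No integral model is used for this.
Instead, we pass to infinite level at $p$, and filter the Jacquet module of
the cohomology by the Bruhat strata of the Hodge--Tate flag variety. Igusa
stacks (\cite{ZhM}, \cite{Kim}) and the work of Fargues and Scholze \cite{FS}
give a congruence relation on each graded piece. It turns out that the
\emph{highest} Frobenius weight sits in a \emph{sub}module, which leaves no
room for the monodromy in question. The filtration is a form of the
compatibility of Hecke operators with constant terms, familiar from \cite{BG}
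and \cite{Ham}.

We do not remove $(+)$, and at exceptional primes we only obtain the weaker
statement \ref{3E}~(i). Nor do we show that the Abel--Jacobi invariant of $z$
is non-zero, or bound the rank from above.

\medskip{\bf Notations and Conventions:}\quad
Cycles and Betti cohomology have coefficients in $\Qb\subset\BC$; thus
``of infinite order'' means non-zero in $\Chow\otimes\Qb$. We fix isomorphisms
$\BC\cong\Qb_\ell$. The cohomology of a variety over $\BQ$ is considered
together with its weight filtration $W_\bullet$, the filtrations $F^\bullet$
and $\overline F{}^\bullet$ on its complexification, the involution
$F_\infty$ induced by complex conjugation, and the Galois action on its
$\ell$-adic realization. Direct images are derived. An algebraic
representation and the sheaf attached to it by the canonical construction are
denoted by the same letter. We write $\Mot(g)$ for the motive of a newform $g$
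(\cite{Sl1}).

Parabolic induction $\Ind$ and the Jacquet functor $\Jac$ are normalized. By
$\rho_{\pi,p}$ we mean the parameter of \cite{FS}, composed with the standard
representation. It is independent of $\ell$ (\cite{Sz2}), and it is the Satake
parameter if $\pi_p$ is unramified. For its comparison with the endoscopic
classification, which we do not need, see \cite{D2}.

\section{Cycles in toroidal compactifications}

This section contains the geometric part of the argument. We first determine
the part of the boundary cohomology belonging to $f$ and $\pi$ (\ref{1A}).
Then we show that the relevant classes are algebraic (\ref{1C}). Finally
(\ref{1D}), we describe what happens if one of the resulting cycles is
rationally trivial.\\

Set $V:=V_0\oplus J\oplus J^*$, with dual isotropic planes $J$ and $J^*$. Set
$n:=2m+2$ and $G:=\mathrm{GSpin}(V)$. Representations of $\SO(V)$ and of its
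subgroups are pulled back to $G$ without mention. The stabilizer $P=MU$ of $J$
has Levi quotient $\GL(J)\times\SO(V_0)$ in $\SO(V)$, and modulus character
$\delta=|\det|^{n-1}$. Let $\sigma$ be the unitary cuspidal representation
generated by $f$, and
\[
I(s):=\Ind_{P(\BA)}^{G(\BA)}\bigl(\sigma|\det|^s\otimes\pi\bigr)\;,\qquad
I:=I(\half)=I_\infty\otimes I_\fin\;.
\]
Replacing $\pi$ by $\pi^\vee$ gives $I'$. Everything said about $I$ applies to
$I'$, and the corresponding objects carry a prime. We realize $\pi$ by
algebraic modular forms, so that $I_\fin$ is defined over $\Qb$. By $(+)$, the
infinitesimal character
\[
\lambda:=(k/2,\,1-k/2,\,\lambda_1,\dots,\lambda_m)
\]
of $I_\infty$ consists of integers with distinct absolute values. Hence it is
that of $\BV^\vee$, for an irreducible algebraic representation $\BV$ of
$\SO(V)$. We have $\BV'=\BV^\vee$, and both are of weight $0$.

Let $K=\prod K_p\subset G(\BA_\fin)$ be a small neat open compact subgroup,
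and $X$ the Shimura variety of level $K$. It is defined over $\BQ$, and has
dimension $n$. Write
\[
X\stackrel{j}{\hookrightarrow}X^*\stackrel{i}{\hookleftarrow}
\partial=\partial_1\cup\partial_0
\]
for the Baily--Borel compactification. Here $\partial_1$ is a union of modular
curves, belonging to $P$, and $\partial_0$ is finite. Let $\Sigma$ be a finite
set of primes outside of which $K$ is hyperspecial and $I$ is unramified. Let
$\BT$ be the Hecke algebra away from $\Sigma$, and $\Fm\subset\BT$ the maximal
ideal of $I$. For a closed $\BT$-stable union $S\subset\partial$ of boundary
components, defined over $\BQ$, set
\[
H(S):=H^n(X^*-S,j_!\BV)_\Fm\;,\qquad
H^q_\partial:=H^q(\partial_1,i^*j_*\BV)_\Fm\;.
\]
There is a restriction map $\res:H(S)\to H^n(X,\BV)_\Fm\to H^n_\partial$.
Denote by $H_f$ the Tate twist of $\Mot(f)$ of weight $n+1$.

\begin{Lem}\label{1A}
(i) $H^{n-1}_\partial$ is pure of weight $n-1$, and $H^n_\partial$ is pure of
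weight $n+1$. The latter contains $I_\fin^K\otimes H_f$, compatibly with all
structures.\\
(ii) The kernel of $H(S)\to H^n(X,\BV)_\Fm$ is $W_{n-1}H(S)$. Its image
consists of the classes whose restriction to $\partial_1$ is supported on $S$.
The kernel of $\res$ is $W_nH(S)$.
\end{Lem}

\begin{Proof}
For $v\notin\Sigma$, the eigenvalues of the Satake parameter of $I_v$ have
absolute values $1$ and $v^{\pm1/2}$. By Kostant's theorem, the cohomology of
a face of the Borel--Serre boundary is induced from cohomology of the Levi
quotient, with coefficients whose infinitesimal characters are signed
permutations of $\lambda$. A factor $\GL_1$ receiving the coordinate $c$
contributes a Satake eigenvalue of absolute value $v^{\pm c}$. So $c=0$ if
$\Fm$ is to occur.

The minimal parabolic has two such factors, and at most one coordinate of
$\lambda$ is zero. So $\Fm$ does not occur in its faces. The stabilizer of an
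isotropic line has Levi quotient $\GL_1\times\SO(n-1,1)$. If $c=0$, then the
second factor receives no zero coordinate. Its coefficients are then not
invariant under the Cartan involution, and have no interior cohomology
(\cite{BW}~II.6.12). Their cohomology thus injects into that of the minimal
faces, and again $\Fm$ does not occur. It follows that
\[
H^\bullet(\partial-S,i^*j_*\BV)_\Fm=H^\bullet(\partial_1-S,i^*j_*\BV)_\Fm\;,
\]
and that only cuspidal classes on the modular curves contribute.

On $\partial_1$, the complex $i^*j_*\BV$ is the sum of the
$H^q(\mathrm{Lie}\,U,\BV)[-q]$ (\cite{P2}~(5.3.1), \cite{BuW}). Therefore
$H^\bullet_\partial$ is a sum of pieces
\[
\Ind\bigl(\tilde\sigma|\det|^s\otimes\tilde\pi\bigr)_\fin^K\otimes
\Mot(\tilde f)(*)\;,
\]
where $\tilde\sigma$ is the unitary representation of a newform $\tilde f$.
The weight cocharacter of the boundary datum is central in $\GL(J)$, and the
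piece has weight $n+2s$. Here $2s$ is the sum of the two coordinates received
by $\GL(J)$, which is not zero. Comparing Satake parameters, we get
$s=\pm\half$ and $\tilde\sigma=\sigma$. The degree $q$ is the number of roots
of $U$ which are positive on the permuted $\lambda$. By $(+)$, it is $n-1$ for
$s=\half$, and $n-2$ for $s=-\half$. This proves (i).

Part (ii) follows from the exact sequence
\[
H^{n-1}(\partial_1-S,i^*j_*\BV)_\Fm\to H(S)\to H^n(X,\BV)_\Fm\to
H^n(\partial_1-S,i^*j_*\BV)_\Fm\;,
\]
since $H^n(X,\BV)$ has weights $\ge n$, and interior cohomology is pure.
\end{Proof}

Fix two odd primes $q_1\ne q_2$ at which $\sigma$ and $\pi$ are unramified,
and at which a fixed lattice in $V$, compatible with the decomposition of $V$,
is self-dual. We also ask that its Clifford algebra $C(V)$ be self-dual there
for the symplectic form defining the Kuga--Satake embedding
$G\subset\GSp(C(V))$. Take for $K_{q_a}$ the principal congruence subgroup of
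level $q_a$, $a=1,2$. Each boundary component then determines an isotropic
subspace of $V$ modulo $q_a$. Let $S_a$, resp.\ $S'_a$, be the union of the
components for which this subspace is contained in $J$, resp.\ in $J^*$. These
sets are closed, $\BT$-stable and defined over $\BQ$, and
$S_a\cap S'_a=\emptyset$. From now on,
\[
S:=S_1\cap S_2\;,\qquad S':=S'_1\cap S'_2\;.
\]
We use two primes so that, for any $p$, one of them separates $S$ from $S'$
and differs from $p$.

Let $w$ be the Weyl element exchanging $J$ and $J^*$. A \emph{separated pair}
consists of $K$-invariant, $\Qb$-rational vectors
$\Phi=\otimes\Phi_p\in I_\fin$ and $\Phi'=\otimes\Phi'_p\in I'_\fin$,
normalized spherical outside $\Sigma$, such that $\Phi_{q_a}$ is supported on
$P(\BQ_{q_a})K_{q_a}$, and $\Phi'_{q_a}$ on $P(\BQ_{q_a})wK_{q_a}$, for
$a=1,2$. Thus $\Phi$ is supported on the components in $S$, and $\Phi'$ on
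those in $S'$. Set
\[
\bH:=\Hom(H_f,H(S))\;,\qquad\bH':=\Hom(H_f,H'(S'))\;.
\]
These have weights $-2$, $-1$, $0$. Since $S\cap S'=\emptyset$, the cup product
of $H(S)$ and $H'(S')$ takes values in $H^{2n}_c(X)$. Together with the
alternating form on $H_f$, it gives
\[
\langle\;,\,\rangle:\bH\times\bH'\longrightarrow\Qb(1)\;.
\]
A \emph{lift} of $\Phi$ is an element $\xi$ of $\bH$, or of one of its scalar
extensions, such that $\res\xi(\alpha)=\Phi\otimes\alpha$ for all
$\alpha\in H_f$. Two lifts differ by an element of $W_{-1}\bH$. For the rest
of this section, assume that $\Phi$ and $\Phi'$ admit lifts; this will be
proved in \ref{2D} if $L(\half,f\times\pi)=0$. We let $\eta$ denote a lift of
$\Phi'$.

The restriction of $\langle\;,\eta\rangle$ to $W_{-2}\bH$ does not depend on
$\eta$, and is a morphism to $\Qb(1)$. Choose lifts $\xi_1\in F^0\bH_\BC$ and
$\xi_2\in\overline F{}^0\bH_\BC$ of $\Phi$ which agree modulo $W_{-2}$. This is
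possible because $\mathrm{Gr}^W_{-1}=F^0\oplus\overline F{}^0$. The number
\[
h_\infty(\Phi,\Phi'):=\half\langle\xi_1-\xi_2,\eta\rangle\in\BC
\]
is independent of the choices.\\

We now pass to constant coefficients. For a suitable $e\ge1$, the sheaf $\BV$
is a direct factor of $R^{2e}\varpi_*\Qb(e)$, where $\varpi:\CA\to X$ is a
power of the Kuga--Satake abelian scheme. Dually, $\BV'$ is a direct factor of
$R^{2e'}\varpi_*\Qb(e')$, where $e+e'$ is the relative dimension. The variety
$\CA$ is a mixed Shimura variety. Let $\Ab$ be a smooth projective toroidal
compactification over $\BQ$ (\cite{P1}~Ch.~9, 12). It maps to $X^*$. Let $D$
and $D'$ be the preimages of $S$ and $S'$. Let $B$ be the Kuga--Sato variety of
dimension $k-1$ carrying $\Mot(f)$, and set
\[
Y:=\Ab\times B\;,\qquad Z:=D\times B\;,\qquad Z':=D'\times B\;,
\]
$r:=e+(n+k)/2$ and $r':=e'+(n+k)/2$. Then $r+r'=\dim Y+1$. The decomposition
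of $\varpi_*\Qb$ under multiplication by integers yields morphisms
\[
\iota:\bH\to H^{2r-1}(Y-Z,Z')(r)\;,\qquad
\iota':\bH'\to H^{2r'-1}(Y-Z',Z)(r')\;,
\]
under which $\langle\;,\,\rangle$ corresponds to the Poincar\'e pairing. It
also yields a projection
\[
\pr:H^{2r-1}(Y-Z)(r)\longrightarrow\Hom\bigl(H_f,H^n(X,\BV)_\Fm\bigr)
\]
such that $\pr\circ\,\iota$ is the map induced by \ref{1A}~(ii). The group
$H^{2r}_Z(Y)(r)$ has weights $\ge0$. Hence the residue of $\iota\xi$ in this
group is the same for all lifts $\xi$ of $\Phi$. Call it $c(\Phi)$. It is
Galois invariant, and maps to zero in $H^{2r}(Y)(r)$.

For a variety $T$ over $\Qb$, let $\mathfrak h(T)$ be the sum of the lowest
weight parts $W_{-q}H^{\rm BM}_q(T)$ of Borel--Moore homology.

\begin{Lem}\label{1B}
$\mathfrak h(D)$ is spanned by the images of Tate motives, and of Tate twists
of motives of newforms, under algebraic correspondences defined over $\Qb$.
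\end{Lem}

\begin{Proof}
Say that $T$ is \emph{modular} if it has this property. For $T_0\subset T$
closed, the sequence
$\mathfrak h(T_0)\to\mathfrak h(T)\to\mathfrak h(T-T_0)\to0$ is exact, and
correspondences extend by taking closures. So $T$ is modular if $T_0$ and
$T-T_0$ are. Modularity passes to open subsets, to vector bundles, hence to
torsors under split tori, and to images under finite surjections.

The strata of $D$ are finite quotients of mixed Shimura varieties
(\cite{P1}~12.4). Over $\partial_0$, the components of these are tori. Over
$\partial_1$, they are, up to a finite covering, split torus torsors over
powers of the universal elliptic curve over a modular curve. Indeed, the part
of weight $-1$ of the unipotent radical is a sum of standard representations
of $\mathrm{SL}_2$. The relative motive of such a power is a sum of Tate twists
of symmetric powers of the relative $H^1$. Its $\mathfrak h$ thus consists of
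Tate classes and of parabolic cohomology, and it is modular.
\end{Proof}

\begin{Prop}\label{1C}
There is a cycle $z=z(\Phi)$ of codimension $r$ on $Y$, defined over $\BQ$ and
supported on $Z$, whose class in $H^{2r}_Z(Y)(r)$ is $c(\Phi)$. Any such cycle
is homologically trivial on $Y$.
\end{Prop}

\begin{Proof}
$c(\Phi)$ is a Galois equivariant map from $H_f$ to a Tate twist of
$\mathfrak h(D)$. Over a large number field, the sum of the motives in
\ref{1B} is a semisimple Galois module, so that $c(\Phi)$ lifts to it. Since
$f$ has no complex multiplication, $H_f$ is irreducible under every open
subgroup (\cite{Ri}). A non-zero component $H_f\to\Mot(g)(*)$ therefore forces
$g$ to be a twist of $f$ by a Dirichlet character, and is a multiple of the
twisting correspondence. Thus $c(\Phi)$ lies in the $\Qb_\ell$-span, hence in
the $\Qb$-span of the classes of cycles on $Z_{\Qb}$. Now average over the
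Galois group.
\end{Proof}

Fix any such $z$, and likewise $z'=z(\Phi')$ on $Z'$. The construction of
$h_\infty(\Phi,\Phi')$, transported by $\iota$ and $\iota'$, is the
construction of the height of the biextension of $z$ and $z'$. Up to
normalization, $h_\infty(\Phi,\Phi')$ is thus their archimedean height pairing
(\cite{Hai}~\S\,3). Write $N_p$ for the monodromy operator at $p\ne\ell$.

\begin{Prop}\label{1D}
Assume that $z=0$ in $\Chow^r(Y)$. Then there is $u\in\BQ^*\otimes\Qb$ with
the following properties.
\begin{itemize}
\item[(i)] $h_\infty(\Phi,\Phi')=\log|u|=\sum_pv_p(u)\log p$.
\item[(ii)] For every $\ell$, there is an $\ell$-adic lift $\xi$ of $\Phi$,
Galois invariant modulo $W_{-2}$, such that
$\langle N_p\xi,\eta\rangle=\pm v_p(u)$ for all $p\ne\ell$.
\end{itemize}
\end{Prop}

\begin{Proof}
By the localization sequence, the class of $z$ in the Chow group of $Z$ is the
boundary of some $t\in\Chow^r(Y-Z,1)$. The components of $z'$ have dimension
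$r-1$. Pull $t$ back to their resolutions, and push forward to the point. With
the multiplicities of $z'$, this gives
\[
u\in\Chow^1(\mathrm{Spec}\,\BQ,1)\otimes\Qb=\BQ^*\otimes\Qb\;.
\]
Consider the exact sequence
\[
H^{2r-2}(Z')(r)\to A\to\bar A\to H^{2r-1}(Z')(r)\;,
\]
where $A:=H^{2r-1}(Y-Z,Z')(r)$ and $\bar A:=H^{2r-1}(Y-Z)(r)$. The class
$\cl(t)\in\bar A$ spans a copy of $\Qb(0)$, and has residue $c(\Phi)$. It lifts
to $A$, because the last term has negative weights. On the first term,
$\langle\;,\iota'\eta\rangle$ is, up to sign, evaluation on $z'$. By pull-back
and push-out, we get an extension of $\Qb(0)$ by $\Qb(1)$. Regulators commute
with pull-back and proper push-forward, and are computed by the sequence of
relative cohomology (\cite{J}~\S\,9). So this is the Kummer extension of
$u^{\pm1}$, both in the Hodge and in the $\ell$-adic realization.

It remains to compare $\cl(t)$ with lifts of $\Phi$. The kernel of the residue
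on $\bar A$ is pure of weight $-1$. In particular, $\iota(W_{-2}\bH)$ maps to
zero in $\bar A$. Hence $\iota\xi_1$ and $\iota\xi_2$ have the same image in
$\bar A$. Its difference with $\cl(t)$ has weight $-1$ and lies in
$F^0\cap\overline F{}^0$, so it is zero. Thus $h_\infty$ is the real period
$\pm\log|u|$ of the Kummer extension. After possibly inverting $u$, we get (i).

If $\xi_0$ is any lift, then $\pr(\cl(t)-\iota\xi_0)$ has weight $-1$, and
hence restricts to zero on $\partial_1$. By \ref{1A}~(ii), $\pr\cl(t)$ is the
image of a lift $\xi$, which is Galois invariant modulo $W_{-2}$. The image of
$\iota\xi$ in $\bar A$ is then Galois invariant, and has residue $c(\Phi)$. For
reasons of weight, it equals $\cl(t)$. Since the monodromy of the Kummer
extension is $v_p(u)$, we get (ii).
\end{Proof}

\section{Heights in the Hodge realization}

The aim of this section is the formula for $h_\infty(\Phi,\Phi')$ in
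Theorem~\ref{2F}. The two lifts of $\Phi$ are represented by Eisenstein series
(\ref{2D}). Their difference is the differential of a third Eisenstein series,
and the height is read off from its constant term.\\

Let $E(\;,s)$ be the Eisenstein series on $I(s)$, and $T(s):I(s)\to I(-s)$ the
standard intertwining operator. The constant term of $E$ along $P$ is $1+T(s)$.
Those along the other standard proper parabolics vanish. The poles of $E$ are
those of $T$ (\cite{MW}~IV.1). On vectors which are spherical outside
$\Sigma$, we have (\cite{La})
\[
T(s)=\frac{L^\Sigma(s,f\times\pi)\,\zeta^\Sigma(2s)}
{L^\Sigma(s+1,f\times\pi)\,\zeta^\Sigma(2s+1)}\cdot
T_\infty(s)\otimes\bigotimes_{p\in\Sigma}T_p(s)\;.
\]
This gives the meromorphic continuation of $L^\Sigma$. Since $\sigma$ and $\pi$
are tempered, the local operators $T_v:=T_v(\half)$ converge and are non-zero,
the Euler product converges at $\tfrac32$, and the order of $L^\Sigma$ at
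$\half$ does not depend on $\Sigma$.

\emph{From now on, we assume that $L^\Sigma(\half,f\times\pi)=0$.} The zero
cancels the pole of $\zeta^\Sigma(2s)$. So $E:=E(\;,\half)$ is defined, and
\begin{equation}\label{2eq}
T(\half)=\frac{\mathrm{Res}_{s=1/2}\,\zeta^\Sigma(2s)}{\zeta^\Sigma(2)}\cdot
\frac{(L^\Sigma)'(\half,f\times\pi)}{L^\Sigma(\tfrac32,f\times\pi)}\cdot
T_\infty\otimes\bigotimes_{p\in\Sigma}T_p\;.
\end{equation}

Let $\mathfrak g=\mathfrak k\oplus\mathfrak p$ be the Lie algebra of
$\SO(V)(\BR)$, and $K_\infty=\SO(n)\times\SO(2)$. For a
$(\mathfrak g,K_\infty)$-module $\Pi$, set
\[
C^\bullet(\Pi):=\Hom_{K_\infty}(\Lambda^\bullet\mathfrak p,\Pi\otimes\BV)\;,
\]
and denote the cohomology by $H^\bullet(\Pi)$. The Hodge decompositions of
$\mathfrak p$ and $\BV$ define a total Hodge type on cochains. The differential
$d$ is the sum of two components, of types $(1,0)$ and $(0,1)$. The module
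$I_\infty$ is the sum of two standard modules $I^\pm$, induced from the
holomorphic and the antiholomorphic half of $\sigma_\infty$. Under the
identification of \ref{1A}~(i), we have $H^n(I_\infty)=H_{f,\BC}$.

\begin{Lem}\label{2A}
Let $I^0$ be one of $I^\pm$, and $I^{00}$ the kernel of $T_\infty$ on it. There
are integers $a+b=n+1$, a cochain $\gamma\in C^{n-1}(I^0)$ of type
$(a-1,b-1)$, and cocycles $\varphi_1,\varphi_2\in C^n(I^{00})$ of types
$(a,b-1)$ and $(a-1,b)$, such that:
\begin{itemize}
\item[(i)] $d\gamma=\varphi_1-\varphi_2$;
\item[(ii)] the class of $\varphi_1$ is a basis of $H^n(I^0)$;
\item[(iii)] the class of $T_\infty\gamma$ in $H^{n-1}(I_\infty(-\half))$ is
not zero.
\end{itemize}
\end{Lem}

\begin{Proof}
The Cartan subgroup of $I^0$ has a single positive real root. On its coroot,
$\lambda$ takes the value $k/2+(1-k/2)=1$. So this root is simple for the
positive system defined by $\lambda$. Let $\mathfrak q=\mathfrak l+\mathfrak u$
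be the corresponding $\theta$-stable parabolic. Its Levi subgroup is
$U(1,1)\times U(1)^m$, and $\dim\mathfrak u\cap\mathfrak p=n-1$. Then $I^0$ is
obtained by cohomological induction from $\mathfrak q$, in the good range,
starting from a principal series $I_{\mathfrak l}$ (\cite{V}~Ch.~8; see the
proof of \cite{VZ}~Thm.~6.16). The unique irreducible quotient of
$I_{\mathfrak l}$ is a character, and the kernel is the sum $D_1\oplus D_2$ of
two discrete series. In the good range, induction is exact, preserves
irreducibility, and shifts cohomology by $n-1$ (\cite{V}~6.3, \cite{VZ}~\S\,5).

Therefore, $I^{00}=\Pi_1\oplus\Pi_2$ with discrete series $\Pi_1$, $\Pi_2$.
Each complex $C^\bullet(\Pi_\nu)$ is a line in degree $n$, and the Hodge types
of the two lines are different. The quotient $I^0/I^{00}$ is unitary, and its
complex consists of two lines, in degrees $n\pm1$. Let $\gamma$ be a basis of
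$C^{n-1}(I^0)=C^{n-1}(I^0/I^{00})$. Then $d\gamma$ lies in
$C^n(\Pi_1)\oplus C^n(\Pi_2)$. If the component in $\Pi_1$, say, were zero,
then $H^{n-1}(I^0/\Pi_2)$ would be non-zero. This is impossible, since the
character is not a submodule of $I_{\mathfrak l}/D_2$. So both components are
non-zero, and they define $\varphi_1$ and $-\varphi_2$. The long exact sequence
gives (ii). The cokernel of $T_\infty$ consists of discrete series, whence
(iii).
\end{Proof}

In the next two statements, $S$ may be any set as in \ref{1A}. Call a smooth
$\BV$-valued form on $X(\BC)$ \emph{$S$-moderate} if it has uniform moderate
growth, and decreases rapidly near each point of $\partial-S$. The sheaves on
$X^*$ of forms of moderate growth, resp.\ of rapid decrease, resolve $j_*\BV$,
resp.\ $j_!\BV$ (\cite{Bo}). So a closed $S$-moderate $n$-form has a class in
$H^n(X^*-S,j_!\BV)_\BC$, and cup products with values in $H^{2n}_c(X)$ are
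given by integration.

\begin{Lem}\label{2C}
If a closed $S$-moderate $n$-form lies pointwise in $F^a$, then so does its
class. The same holds for $\overline F{}^b$.
\end{Lem}

\begin{Proof}
It suffices to show that the class is orthogonal to $F^{n-a+1}$ of the dual
group $H^n_c(X^*-S,j_*\BV^\vee)$. Choose a smooth toroidal compactification of
$X$, with boundary $\Delta$, in which the preimage $\Delta_S$ of $S$ is a
divisor. The dual group and its Hodge filtration are computed by the de Rham
complex of the canonical extension, with logarithmic poles along $\Delta$ and
twisted by $-\Delta_S$. So a class in $F^{n-a+1}$ is represented by a
$C^\infty$ logarithmic form in $F^{n-a+1}$ which vanishes along $\Delta_S$.
This form has moderate growth (\cite{Mu}), and decreases rapidly near $S$. The
pairing is the integral of the exterior product, and this product is zero for
reasons of type. For $\overline F$, conjugate.
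\end{Proof}

\begin{Prop}\label{2D}
Let $\Phi\in I_\fin^K$ be supported on the components in $S$, and let
$\varphi\in C^n(\ker T_\infty)$. Then $E(\Phi\otimes\varphi)$ is closed and
$S$-moderate. Its class lies in $H(S)_\BC$, and is mapped by $\res$ to
$\Phi\otimes[\varphi]$. In particular, $\Phi$ admits a lift.
\end{Prop}

\begin{Proof}
The form is closed since $\varphi$ is, and it is killed by $\Fm$. Its only
non-zero proper constant term is $\Phi\otimes\varphi$. Since $S$ is closed, a
neighbourhood of a point of $\partial-S$ is covered by finitely many Siegel
sets belonging to components outside $S$. On these, all proper constant terms
vanish, and so the form decreases rapidly (\cite{MW}~I.2.12). Restriction to
the boundary is given by the constant term. The last claim follows from
\ref{2A}~(ii).
\end{Proof}

The contragredient of $I'_v$ is $I_v(-\half)$. Denote the pairing between them
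by $(\;,\,)_v$.

\begin{Lem}\label{2E}
If $K$ is small enough, then there is a separated pair such that
$(T_p\Phi_p,\Phi'_p)_p\ne0$ for all $p\in\Sigma$.
\end{Lem}

\begin{Proof}
For $p\ne q_1,q_2$, use that $T_p\ne0$. For $p=q_a$, the support condition
shows that $T_p\Phi_p(w)$ is a volume times $\Phi_p(1)$. So it suffices that
$\Phi_p(1)$ and $\Phi'_p(w)$ pair non-trivially.
\end{Proof}

\begin{Thm}\label{2F}
There is a constant $C\ne0$ such that for all separated pairs of level $K$,
\[
h_\infty(\Phi,\Phi')=C\cdot
\frac{(L^\Sigma)'(\half,f\times\pi)}{L^\Sigma(\tfrac32,f\times\pi)}\cdot
\prod_{p\in\Sigma}(T_p\Phi_p,\Phi'_p)_p\;.
\]
\end{Thm}

\begin{Proof}
Apply \ref{2A} to $I^+$, and let $x_\nu$ be the class of
$E(\Phi\otimes\varphi_\nu)$. By \ref{2C}, we have $x_1\in F^a$ and
$x_2\in\overline F{}^b$. The difference $x_1-x_2$ is represented by
$dE(\Phi\otimes\gamma)$. It is zero in $H^n(X,\BV)$, and so it lies in
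$W_{n-1}$. In particular, $\alpha:=[\varphi_1]\in H_{f,\BC}$ has type $(a,b)$.
Since $a+b$ is odd, $\alpha$ and $F_\infty\alpha$ form a basis. Define
\[
\xi_1:\quad\alpha\longmapsto x_1\;,\quad F_\infty\alpha\longmapsto F_\infty x_2\;,
\]
and $\xi_2:=F_\infty\xi_1$. These are lifts of $\Phi$ in $F^0$ and
$\overline F{}^0$. We have $\xi_1-\xi_2=\zeta-F_\infty\zeta$, where
$\zeta\in W_{-2}\bH_\BC$ maps $\alpha$ to $x_1-x_2$, and $F_\infty\alpha$ to
zero. As $F_\infty$ acts by $-1$ on $\Qb(1)$, we get
$h_\infty=\langle\zeta,\eta\rangle$. Up to a non-zero constant, this is
\[
\Omega:=\int_{X(\BC)}dE(\Phi\otimes\gamma)\wedge E(\Phi'\otimes\varphi')\;,
\]
where $\varphi'\in C^n(\ker T'_\infty)$ represents $F_\infty\alpha$.

Let $y$ be the function on $G(\BA)$ obtained from $|\det|$ by the Iwasawa
decomposition. Let $\chi$ be a smooth function of $y$, equal to $0$ for small
$y$, and to $1$ for large $y$. Write $\theta$ for summation over
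$P(\BQ)\backslash G(\BQ)$. Then
\[
\omega:=E(\Phi'\otimes\varphi')-\theta(\chi\cdot\Phi'\otimes\varphi')
\]
is a smoothed truncation of an Eisenstein series. Hence it decreases rapidly
(\cite{MW}~I.2.13, II.1.10), as does
$d\omega=-\theta(d\chi\wedge\Phi'\otimes\varphi')$.

The integral of
$dE(\Phi\otimes\gamma)\wedge\theta(\chi\cdot\Phi'\otimes\varphi')$ can be
unfolded. Indeed, let $\tau$ be the variable in a Siegel set for $\GL(J)$, and
let $\epsilon>0$ be small. Where $\mathrm{Im}\,\tau\ge y^\epsilon$, absolute
convergence follows from the decay of cusp forms. Where
$\mathrm{Im}\,\tau\le y^\epsilon$, we are in a Siegel set for $G$ belonging to
a component in $S'$, and $dE(\Phi\otimes\gamma)$ decreases rapidly. The
unfolded integral is zero, because the constant term is $\Phi\otimes d\gamma$,
and $\Phi$ and $\Phi'$ have disjoint supports. By Stokes' theorem, and by
unfolding again,
\begin{eqnarray*}
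\Omega&=&\pm\int_{X(\BC)}E(\Phi\otimes\gamma)\wedge
\theta(d\chi\wedge\Phi'\otimes\varphi')\\
&=&\pm\int_{P(\BQ)U(\BA)\backslash G(\BA)}
T(\half)(\Phi\otimes\gamma)\wedge d\chi\wedge\Phi'\otimes\varphi'\;,
\end{eqnarray*}
the last integral being taken modulo the centre. The term $\Phi\otimes\gamma$
of the constant term has dropped out as before. Now integrate over $y$, and use
(\ref{2eq}). We obtain the formula of the theorem, where $C$ is a non-zero
multiple of
\[
(T_\infty\gamma,\;d\log y\wedge\varphi')_\infty\;.
\]

It remains to see that this number is not zero. Multiplication by $d\log y$
maps $H^n(I'_\infty)$ isomorphically onto $H^{n+1}(I'_\infty)$
(\cite{BW}~III.3.3). By \ref{2A}~(iii) and Poincar\'e duality, our expression
is a non-zero linear form in $[\varphi']\in H_{f,\BC}$. By \ref{2A}, applied to
$I'_\infty$, the class $\alpha$ has representatives of type $(a,b-1)$ and of
type $(a-1,b)$. One of $2a-1$, $2b-1$ exceeds $n$. So the linear form vanishes
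on $\alpha$, and hence not on $F_\infty\alpha$.
\end{Proof}

\section{Heights in the $\ell$-adic realization}

In this section, we show that the monodromy in \ref{1D}~(ii) vanishes at every
prime which is not exceptional (\ref{3D}), and deduce our main result
(\ref{3E}). The local ingredient is a statement on arbitrary sheaves on the
stack $\Bun_G$ of $G$-bundles on the Fargues--Fontaine curve (\ref{3A}). In
\ref{3B}, we check that it applies to our cohomology groups. We end with the
case of triple products.\\

Fix a prime $p$, and an odd prime $\ell\ne p$. Let $\CW$ be the Weil group of
$\BQ_p$, and $N=N_p$. Let $O$ be the ring of integers in a sufficiently large
finite extension of $\BQ_\ell(\sqrt p)$, and $\Lambda$ a finite quotient of
$O$. The Hodge--Tate flag variety $\Fl$ of $X$ is the quadric of isotropic
lines in $V$. Modification of the trivial bundle defines the Beauville--Laszlo
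map $[\Fl/G(\BQ_p)]\to\Bun_G$. For $\CF\in D_{\text{\'et}}(\Bun_G,\Lambda)$,
set
\[
H^q(\CF):=\varinjlim_{K_p}H^q\bigl([\Fl_{\BC_p}/K_p],\CF\bigr)\;.
\]
This is a smooth representation of $G(\BQ_p)$, with a commuting action of
$\CW$. Up to the shift and twist $[n](n/2)$, it is the stalk at the trivial
bundle of a Hecke operator applied to $\CF$ (\cite{FS}~IX.2). Let $\mathfrak Z$
be the Bernstein centre of $M(\BQ_p)$ over $O$. For $s\in\half\mathbb Z$, set
\[
\rho_1(s):=\rho_{f,p}^{\rm ss}(s-\tfrac n2)\;,\quad
\rho_2(s):=\rho_{\pi,p}(-\tfrac n2)\;,\quad
\rho_3(s):=\rho_{f,p}^{\rm ss}(-s-\tfrac n2)\;.
\]

\begin{Prop}\label{3A}
The Jacquet module $\Jac H^q(\CF)$ with respect to $P$ has a filtration
\[
0=\Fil_0\subset\Fil_1\subset\Fil_2\subset\Fil_3=\Jac H^q(\CF)\;,
\]
stable under $M(\BQ_p)\times\CW$, with the following property. For
$x\in O[\CW]$ and $j=1,2,3$, there is a polynomial $Q_{j,x}$ over
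$\mathfrak Z$, independent of $\CF$ and $\Lambda$, such that $Q_{j,x}(x)$ kills
$\Fil_j/\Fil_{j-1}$. Its specialization at $\sigma_p|\det|^s\otimes\pi_p$ is
the characteristic polynomial of $x$ on $\rho_j(s)$.
\end{Prop}

\begin{Proof}
The group $P$ has three orbits on $\Fl$. The open orbit $\Fl_1$ consists of the
lines not contained in $J^\perp$, the orbit $\Fl_2$ of the lines in $J^\perp$
but not in $J$, and $\Fl_3$ of the lines in $J$. They are bundles of affine
spaces, of ranks $n-1$, $2$, $0$, over flag varieties $\Fl_{M,j}$ of $M$. These
are $\mathbb P(V/J^\perp)$, the quadric of $V_0$, and $\mathbb P(J)$, of
dimensions $n_j=1$, $n-4$, $1$. Since $\Jac$ is exact, excision gives a
filtration whose $j$-th graded piece is a subquotient of
$\Jac H^q_c(\Fl_j,\CF)$.

Over $\Fl_j$, the modified bundle inherits a reduction to $P$, and its Levi
quotient is the modification given by $\Fl_{M,j}$. We get a map
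\[
[\Fl_j/P(\BQ_p)]\longrightarrow[\Fl_{M,j}/M(\BQ_p)]\times_{\Bun_M}\Bun_P\;.
\]
A $P$-bundle with trivial Levi quotient is locally trivial, because $H^1$ of
the structure sheaf of the curve vanishes locally. So a fibre of this map
parametrizes \emph{all} modifications of a given $P$-bundle, of the type
inverse to that of $\Fl$, which induce a given modification of the Levi
quotient. Inverting a modification exchanges the orbits $\Fl_j$ and
$\Fl_{4-j}$. The map is therefore a bundle of affine spaces, of rank
$c_j=0$, $2$, $n-1$.

Let $\CF_M$ be the pull-back of $\CF$ to $\Bun_P$, followed by the direct image
with compact supports to $\Bun_M$; see \cite{HHS} for the formalism. For
$[*/P(\BQ_p)]\to[*/M(\BQ_p)]$, this direct image is the limit of the invariants
under open compact subgroups of $U(\BQ_p)$, along the trace maps. So it is the
functor of co-invariants twisted by $\delta^{-1}$, that is,
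$\Jac\otimes\,\delta^{-1/2}$. By base change, we obtain an
$M(\BQ_p)\times\CW$-equivariant isomorphism
\[
\Jac R\Gamma_c(\Fl_j,\CF)\otimes\delta^{-1/2}\cong
R\Gamma(\Fl_{M,j},\CF_M)(-c_j)[-2c_j]\;.
\]
Up to a shift and the twist $(-c_j-n_j/2)$, the right hand side is the stalk at
the trivial bundle of a Hecke operator for $M$, applied to $\CF_M$. Let $R_j$
be the representation of ${}^LM$ defining this operator. Under the spectral
action (\cite{FS}~X.0.1), the operator is given by a vector bundle with
$\CW$-action on the stack of $L$-parameters. So the action of $x$ satisfies the
Cayley--Hamilton identity (this is the argument of \cite{Ko}). We get
polynomials $Q_{j,x}$ killing $\Jac H^\bullet_c(\Fl_j,\CF)$, whose
specialization at an irreducible representation $\tau$ is the characteristic
polynomial of $x$ on
\begin{equation}\label{3eq}
\bigl(R_j\circ\phi_{\tau\otimes\delta^{-1/2}}\bigr)(-c_j-n_j/2)\;.
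\end{equation}
Here $\phi$ denotes the parameter of \cite{FS}.

These parameters are compatible with central quotients and with products, and
for $\GL_2$ they are the usual ones (\cite{FS}~IX.6, IX.7.4). Now $R_2$ is the
standard representation of the orthogonal factor, while $R_1$ and $R_3$ are
the standard representation of $\GL_2$ and its dual, in some order. Twisting
$\tau$ by $|\det|^s$ thus twists (\ref{3eq}) by $(\varepsilon s)$, $(0)$,
$(-\varepsilon s)$, for a sign $\varepsilon$. To find it, take $\CF=\Lambda$.
Then $\tau=\delta^{-1/2}$, and $H^\bullet_c(\Fl_1)$ consists of $\Lambda(1-n)$
and $\Lambda(-n)$. On the other hand, (\ref{3eq}) consists of the twists
$\varepsilon(1-n)$ and $\varepsilon(1-n)-1$. Hence $\varepsilon=1$. Since
$\sigma_p$ is self-dual, (\ref{3eq}) equals $\rho_j(s)$ for
$\tau=\sigma_p|\det|^s\otimes\pi_p$.
\end{Proof}

Choose $a\in\{1,2\}$ such that $q_a\ne p$. The set $S_a$ is defined at all
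levels $K^pK_p$, and is stable under $G(\BQ_p)$. Fix a $K^p$-stable
$O$-lattice $\BV_O$ in $\BV\otimes\Qb_\ell$, with reduction $\BV_\Lambda$.

\begin{Prop}\label{3B}
There is an $\CF\in D_{\text{\rm\'et}}(\Bun_G,\Lambda)$ together with
$G(\BQ_p)\times\CW$-equivariant isomorphisms
\[
H^q(\CF)\cong\varinjlim_{K_p}H^q(X^*_{K^pK_p}-S_a,\,j_!\BV_\Lambda)\;.
\]
\end{Prop}

\begin{Proof}
We use a tilde for objects belonging to the Siegel datum of
$\tilde G=\GSp(C(V))$, with a level containing $K^p$ and principal of level
$q_a$ at $q_a$. The index $\infty$ means infinite level at $p$. By
\cite{ZhM}~Thm.~9.40 and \cite{Kim}~Thms.~B--D, there are v-stacks and
isomorphisms
\[
\tilde X^*_\infty\cong\widetilde{\Igs}{}^*\times_{\Bun_{\tilde G}}\widetilde{\Fl}\;,
\qquad X_\infty\cong\Igs\times_{\Bun_G}\Fl\;,
\]
and a compatible map $\Igs\to\widetilde{\Igs}{}^*$. The Hecke action at $p$ is
on the second factor, and the action away from $p$ is on the first. In
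particular, $\BV_\Lambda$ comes from $\Igs$. The Frobenius of the first factor
acts trivially on the product; for $\tilde X^*_\infty$, this follows by density
from the case of $\tilde X_\infty$. This is the property which identifies the
Galois action with the action of $\CW$ on Hecke operators (\cite{D1}~8.4; see
also \cite{CHZ}).

Each boundary component of $\tilde X^*$ determines an isotropic subspace of
$C(V)$ modulo $q_a$. The transvection along a non-zero vector $v$ modulo $q_a$
acts on $\tilde X^*_\infty$. It fixes a point if and only if this point is in
the boundary and $v$ lies in its isotropic subspace. Let $e_1,e_2$ be a basis
of $J$, and $\tilde S$ the common fixed locus of the transvections along the
vectors of $e_1e_2C(V)$. Under the Kuga--Satake embedding, an isotropic
subspace of $V$ with basis $(v_\nu)$ gives the subspace $(\prod v_\nu)C(V)$.
Hence $S_a$ is the preimage of $\tilde S$. Being described by fixed loci for
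the action on the first factor, both $\tilde S$ and the boundary are preimages
of closed subsets of $\widetilde{\Igs}{}^*$. Let $\CZ^\circ\subset\CZ$ be the
complements of the boundary and of $\tilde S$ in
$\widetilde{\Igs}{}^*\times_{\Bun_{\tilde G}}\Bun_G$. We have maps
\[
\Igs\stackrel{g_1}{\longrightarrow}\CZ^\circ
\stackrel{g_2}{\hookrightarrow}\CZ
\stackrel{g_3}{\longrightarrow}\Bun_G\;.
\]
Set $\CF:=g_{3*}\,g_{2!}\,g_{1*}\BV_\Lambda$.

Let $K_p$ be pro-$p$, and $L$ a finite extension of $\breve\BQ_p$. The map
$[\Fl_L/K_p]\to\Bun_G$ is cohomologically smooth (\cite{FS}~IV.1.19). So base
change along it commutes with all three functors (\cite{Sz1}~23.16). The base
change of $\CZ$ is the quotient by $K_p$ of
$(\tilde X^*_\infty-\tilde S)\times_{\widetilde{\Fl}}\Fl_L$. By density,
$(X^*_\infty-S_a)_L$ maps to this space. The map is quasi-compact and
quasi-separated, and $X_\infty$ is the preimage of the interior. Its direct
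image therefore commutes with extension by zero (\cite{Sz1}~17.6), and
\[
R\Gamma([\Fl_L/K_p],\CF)=
R\Gamma\bigl([(X^*_\infty-S_a)_L/K_p],\,j_!\BV_\Lambda\bigr)\;.
\]
The stabilizers are pro-$p$, so the quotient stack may be replaced by the
analytification of $(X^*_{K^pK_p}-S_a)_L$. Now use the comparison between
analytic and algebraic \'etale cohomology (\cite{Hu}~3.7, 3.8), and pass to the
limit over $L$ and $K_p$.
\end{Proof}

Enlarge $\Sigma$ so that it contains $p$, and let $\CH$ be the limit over $K_p$
of the $\ell$-adic realizations of $H(S_a)$. It is an admissible representation
of $G(\BQ_p)$. Set
\[
\tau_0:=\sigma_p|\det|^{-1/2}\otimes\pi_p\;.
\]
By local-global compatibility for $f$, the semisimplification of $H_f$ as a
$\CW$-module is $\rho_1(-\half)$, and that of $H_f(1)$ is $\rho_3(-\half)$.

\begin{Cor}\label{3C}
Let $\CR\subset\CH$ be stable under $G(\BQ_p)\times\CW$, and let $K_M$ be an
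open pro-$p$ subgroup of $M(\BQ_p)$. Let $\CR_0\subset(\Jac\CR)^{K_M}$ be the
generalized eigenspace of $\mathfrak Z$ belonging to $\tau_0$. Then $\CR_0$ has
a $\CW$-submodule $\CR_1$ such that all constituents of $\CR_1$ occur in $H_f$,
and all constituents of $\CR_0/\CR_1$ occur in $\rho_{\pi,p}(-n/2)$ or in
$H_f(1)$.
\end{Cor}

\begin{Proof}
Let $\CH_O$ be the limit of the $H^n(X^*-S_a,j_!\BV_O)$. It is admissible over
$O$. So $A:=(\Jac\CH_O)^{K_M}$ is a finitely generated $O$-module
(\cite{DHKM}~\S\,1). By \ref{3B}, $A\otimes\Lambda$ injects into
$\Jac H^n(\CF)$. Let $A_j$ be the intersection, over all $\Lambda$, of the
preimages of $\Fil_j$. Then $A_0=0$, $A_3=A$, and
$Q_{j,x}(x)A_j\subset A_{j-1}$.

Consider the induced filtration on $\CR_0\subset A\otimes\Qb_\ell$. On its
$j$-th graded piece, every eigenvalue of every $x\in O[\CW]$ is an eigenvalue
on $\rho_j(-\half)$. If there were a constituent not occurring in
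$\rho_j(-\half)$, then the density theorem would give an $x$ acting on it by a
non-zero scalar, and on $\rho_j(-\half)$ by zero.
\end{Proof}

\begin{Thm}\label{3D}
Assume that $p$ is not exceptional. Let $(\Phi,\Phi')$ be a separated pair, and
$\xi$ an $\ell$-adic lift of $\Phi$ which is $\CW$-invariant modulo $W_{-2}$.
Then $\langle N\xi,\eta\rangle=0$.
\end{Thm}

\begin{Proof}
The pairing may be computed with $S_a$ and $S'_a$ in place of $S$ and $S'$. So
we regard $\xi$ as a map $H_f\to\CH$. Normalized by volumes, the pairing is
$G(\BQ_p)$-invariant in the limit. On $W_{n-1}\CH$, it depends only on the
image of the second argument under $\res$. By \ref{2D}, \emph{all} vectors
obtained from $\Phi'$ by changing its $p$-component admit lifts. Since the
contragredient of $I'_p$ is $\Ind\tau_0$, we get a
$G(\BQ_p)\times\CW$-equivariant map
\[
\beta:W_{n-1}\CH\longrightarrow\Ind\tau_0\otimes H_f(1)\;.
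\]
Let $\CR\subset\CH$ be the $G(\BQ_p)$-submodule generated by $W_{n-1}\CH$ and
$\xi(H_f)$. It is stable under $\CW$, and $\CR/W_{n-1}\CH$ is a sum of
quotients of $H_f$. Set $\nu:=1$ if $N=0$ on $H_f$, and $\nu:=2$ otherwise.
Then $N^\nu$ maps $\CR$ to $W_{n-1}\CH$. We claim that
\[
\beta\circ N^\nu=0\quad\text{on }\CR\;.
\]

This map factors through $\CR/W_{n-1}\CH$. Pass to Weil--Deligne
representations, and decompose them into generalized isotypic components under
$\CW$. A morphism $H_f\to H_f(1-\nu)$ can be non-zero only on the components of
the irreducible quotients $\psi$ of $H_f$. By Frobenius reciprocity and the
exactness of $\Jac$, it thus suffices to show that $N^\nu$ kills the
$\psi$-component of $\CR_0$, for each such $\psi$ and each $K_M$.

Let $v$ be in this component. Since $p$ is not exceptional, $\psi$ does not
occur in $\rho_{\pi,p}(-n/2)$. The Frobenius weights of $H_f$ at $p$ are $n+1$
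if $\nu=1$, and $n$ and $n+2$ if $\nu=2$. In both cases, $\psi$ has the highest
of these. So it does not occur in $H_f(1)$ either, and $v\in\CR_1$ by \ref{3C}.
Then $N^\nu v$ lies in the $\psi(\nu)$-component of $\CR_1$. But $\psi(\nu)$
has weight $n-\nu$, and does not occur in $H_f$. Hence $N^\nu v=0$, and the
claim is proved.

Now $N\xi=N\circ\xi-\xi\circ N$ maps $H_f$ to $W_{n-1}\CH$. Composing with
$\beta$ and pairing with $\Phi'_p$, we get an endomorphism $\kappa$ of $H_f$.
Its trace is $\langle N\xi,\eta\rangle$, up to a non-zero constant. If $\nu=1$,
then the claim says that $\kappa=0$. If $\nu=2$, then
$N^2\circ\xi=N\circ(N\xi)+(N\xi)\circ N$, and the claim gives
$N\kappa+\kappa N=0$. For a non-zero nilpotent $N$ in dimension two, this
implies that $\kappa$ has trace zero.
\end{Proof}

We can now put the two realizations together.

\begin{Thm}\label{3E}
Assume $(+)$, and that $L(s,f\times\pi)$ has a simple zero at $s=\half$. Let
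$(\Phi,\Phi')$ be as in \ref{2E}, and let $z$ be any cycle as in \ref{1C}. Then
$z$ is homologically trivial, and $h_\infty(\Phi,\Phi')\ne0$. Furthermore:
\begin{itemize}
\item[(i)] Either $z$ has infinite order in $\Chow^r(Y)$, or the number
$h_\infty(\Phi,\Phi')$ of \ref{2F} is a $\Qb$-linear combination of the
logarithms of the exceptional primes.
\item[(ii)] If no prime is exceptional, for example if $\pi$ has potentially
good reduction everywhere, then $z$ has infinite order.
\end{itemize}
\end{Thm}

\begin{Proof}
The first claims are \ref{1C}, \ref{2D} and \ref{2F}. Suppose that $z=0$ in
$\Chow^r(Y)$, and let $u$ be as in \ref{1D}. If $p$ is not exceptional, choose
an odd $\ell\ne p$. Then \ref{1D}~(ii) and \ref{3D} give $v_p(u)=0$. So (i)
follows from \ref{1D}~(i), and (ii) follows from (i).
\end{Proof}

Beilinson's $\ell$-adic local index of $z$ and $z'$ at $p\ne\ell$ is defined
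when the classes of both cycles vanish in the continuous \'etale cohomology of
$Y_{\BQ_p}$ (\cite{Be}~\S\,2; see also \cite{LL}~App.~B). Conjecturally, this
holds for all homologically trivial cycles.

\begin{Var}\label{3F}
If $p$ is not exceptional, then the local index of $z$ and $z'$ at $p$ is zero
whenever it is defined. So if no prime is exceptional and Beilinson's height of
$z$ and $z'$ is defined, then it is given by the formula of \ref{2F}.
\end{Var}

\begin{Proof}
Choose a class $t$ in $H^{2r-1}$ of the complement of the support of $z$ in
$Y_{\BQ_p}$, with residue $z$. By definition, the index is its value on $z'$,
in $H^1(\BQ_p,\Qb_\ell(1))=\Qb_\ell$. Repeat the proof of \ref{1D}~(ii) over
$\BQ_p$. The only difference is that $\iota\xi$ and $\cl(t)$ may now differ by
a $\CW$-invariant class in the image of $H^{2r-1}(Y)(r)$. This image splits off
from $H^{2r-1}(Y)(r)$ by means of a polarization, and the Hochschild--Serre
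spectral sequence of $Y$ degenerates. So the difference can be absorbed into
the choice of $t$. The index is then $\pm\langle N\xi,\eta\rangle$, and
\ref{3D} applies.
\end{Proof}

\begin{Rem}\label{3G}\rm
By construction, the $\ell$-adic Abel--Jacobi class of $z$ comes from
\[
H^1\bigl(\BQ,\Hom(H_f,\mathrm{Gr}^W_nH(S))\bigr)\;.
\]
By the congruence relation (\cite{D1}) and purity, the eigenvalues of almost
all Frobenius elements on $\mathrm{Gr}^W_nH(S)$ are among those of
$\rho_{\pi,p}(-n/2)$. In this sense, $z$ belongs to the motive of
$f\times\pi$. Note also that \ref{3E} concerns every cycle of class $c(\Phi)$.
So $z$ cannot be made rationally trivial by adding cycles which are
homologically trivial on $Z$, such as those coming from Heegner cycles on the
boundary curves.
\end{Rem}

Finally, let $f_2$ and $f_3$ be newforms of trivial character and of weights
$k_2$ and $k_3$, with representations $\sigma_2$ and $\sigma_3$. Call a local
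component \emph{special} if it is a twist $\chi\St$ of the Steinberg
representation.

\begin{Cor}\label{3H}
Assume that $\sigma_2$ and $\sigma_3$ are square integrable at a common prime,
and that $\pm(k-1)\pm(k_2-1)\pm(k_3-1)\ne1$ for all signs. Assume that at no
prime $p$ does one of the following hold:
\begin{itemize}
\item[(a)] all three local components are special, and the product of the three
characters is trivial;
\item[(b)] exactly one of $\sigma_{2,p}$, $\sigma_{3,p}$ is special, say equal
to $\chi\St$, and the other one is $\chi\otimes\sigma_p$.
\end{itemize}
If $L(s,f\times f_2\times f_3)$ has a simple zero at the centre, then it is one
of the $L$-functions of \ref{3E}, with $m=2$, and the homologically trivial
cycle $z$ has infinite order.
\end{Cor}

\begin{Proof}
Let $V_0$ be the definite quaternion algebra ramified at the common prime, with
its norm form. There is a central isogeny from $\SO(V_0)$ to the square of the
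projective unit group. Pull back the Jacquet--Langlands transfers of $\sigma_2$
and $\sigma_3$, and let $\pi$ be an irreducible constituent. It is tempered,
and
\[
\lambda_1=(k_2+k_3-2)/2\;,\qquad|\lambda_2|=|k_2-k_3|/2\;.
\]
So $(+)$ holds. By \cite{FS}~IX.6, IX.7.4 and \cite{HKW}~Thm.~1.0.3,
$\rho_{\pi,p}$ is the semisimplification of
$\rho_{f_2,p}\otimes\rho_{f_3,p}$. If $\sigma_p=\chi\St$, then $p$ is
exceptional when $\chi(-1)$ occurs in $\rho_{\pi,p}$, which is case (a).
Otherwise, $\rho_{f,p}(-\half)$ has weight one, and $p$ is exceptional in
case (b) only.
\end{Proof}

Neither (a) nor (b) occurs if $f_2$ and $f_3$ have no special component. The
hypotheses are compatible with root number $-1$ in unbalanced weights. For
example, let all three forms be unramified outside $p$, with $\sigma_p=\St$,
and with $\sigma_{2,p}\cong\sigma_{3,p}$ supercuspidal. The local root numbers
are then $-1$ at $p$, and $+1$ at all other places (\cite{Pr}).

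\begin{thebibliography}{DHKM}

\bibitem[BC]{BC} J.~Bajpai, M.~Cavicchi, {\it Bloch--Beilinson conjectures for
Hecke characters and Eisenstein cohomology of Picard surfaces},
arXiv:2203.16435.

\bibitem[Be]{Be} A.~Beilinson, {\it Height pairing between algebraic cycles},
Lect.\ Notes Math.~1289 (1987), 1--25.

\bibitem[BCh]{BCh} J.~Bella\"{\i}che, G.~Chenevier, {\it Formes non
temp\'er\'ees pour $U(3)$ et conjectures de Bloch--Kato}, Ann.\ Sci.\ ENS~37
(2004).

\bibitem[Bl]{Bl} S.~Bloch, {\it Height pairings for algebraic cycles}, J.~Pure
Appl.\ Algebra~34 (1984).

\bibitem[Bo]{Bo} A.~Borel, {\it Stable real cohomology of arithmetic groups
II}, in: Manifolds and Lie groups, Birkh\"auser (1981).

\bibitem[BW]{BW} A.~Borel, N.~Wallach, {\it Continuous cohomology, discrete
subgroups, and representations of reductive groups}, 2nd ed., AMS (2000).

\bibitem[BG]{BG} A.~Braverman, D.~Gaitsgory, {\it Geometric Eisenstein series},
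Invent.\ Math.~150 (2002).

\bibitem[BuW]{BuW} J.I.~Burgos, J.~Wildeshaus, {\it Hodge modules on Shimura
varieties and their higher direct images in the Baily--Borel compactification},
Ann.\ Sci.\ ENS~37 (2004).

\bibitem[CHZ]{CHZ} A.~Caraiani, L.~Hamann, M.~Zhang, {\it Intersection
cohomology of Igusa stacks}, arXiv:2607.25889.

\bibitem[D1]{D1} P.~Daniels, P.~van Hoften, D.~Kim, M.~Zhang, {\it Igusa stacks
and the cohomology of Shimura varieties}, arXiv:2408.01348.

\bibitem[D2]{D2} P.~Daniels, P.~van Hoften, D.~Kim, M.~Zhang, {\it Igusa stacks
and the cohomology of Shimura varieties II}, arXiv:2603.24921.

\bibitem[DHKM]{DHKM} J.-F.~Dat, D.~Helm, R.~Kurinczuk, G.~Moss, {\it Finiteness
for Hecke algebras of $p$-adic groups}, arXiv:2203.04929.

\bibitem[FS]{FS} L.~Fargues, P.~Scholze, {\it Geometrization of the local
Langlands correspondence}, arXiv:2102.13459.

\bibitem[GZ]{GZ} B.~Gross, D.~Zagier, {\it Heegner points and derivatives of
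$L$-series}, Invent.\ Math.~84 (1986).

\bibitem[Hai]{Hai} R.~Hain, {\it Biextensions and heights associated to curves
of odd genus}, Duke Math.~J.~61 (1990).

\bibitem[Ham]{Ham} L.~Hamann, {\it Geometric Eisenstein series, intertwining
operators, and Shin's averaging formula}, arXiv:2209.08175.

\bibitem[HHS]{HHS} L.~Hamann, D.~Hansen, P.~Scholze, {\it Geometric Eisenstein
series I: finiteness theorems}, arXiv:2409.07363.

\bibitem[HKW]{HKW} D.~Hansen, T.~Kaletha, J.~Weinstein, {\it On the Kottwitz
conjecture for local shtuka spaces}, Forum Math.\ Pi~10 (2022).

\bibitem[Har]{Har} G.~Harder, {\it Eisensteinkohomologie und die Konstruktion
gemischter Motive}, Lect.\ Notes Math.~1562 (1993).

\bibitem[Hu]{Hu} R.~Huber, {\it \'Etale cohomology of rigid analytic varieties
and adic spaces}, Vieweg (1996).

\bibitem[J]{J} U.~Jannsen, {\it Mixed motives and algebraic $K$-theory}, Lect.\
Notes Math.~1400 (1990).

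\bibitem[Kim]{Kim} D.~Kim, {\it Uniqueness and functoriality of Igusa stacks},
arXiv:2504.15542.

\bibitem[Ko]{Ko} T.~Koshikawa, {\it Eichler--Shimura relations for local
Shimura varieties}, arXiv:2106.10603.

\bibitem[La]{La} R.P.~Langlands, {\it Euler products}, Yale Univ.\ Press
(1971).

\bibitem[LL]{LL} C.~Li, Y.~Liu, {\it Chow groups and $L$-derivatives of
automorphic motives for unitary groups}, Ann.\ of Math.~194 (2021).

\bibitem[Liu]{Liu} Y.~Liu, {\it Motivic generating functions and
$L$-derivatives of cohomological automorphic representations},
arXiv:2611.10478.

\bibitem[MW]{MW} C.~M\oe glin, J.-L.~Waldspurger, {\it Spectral decomposition
and Eisenstein series}, Cambridge Univ.\ Press (1995).

\bibitem[Mu]{Mu} D.~Mumford, {\it Hirzebruch's proportionality theorem in the
non-compact case}, Invent.\ Math.~42 (1977).

\bibitem[P1]{P1} R.~Pink, {\it Arithmetical compactification of mixed Shimura
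varieties}, Bonner Math.\ Schriften~209 (1990).

\bibitem[P2]{P2} R.~Pink, {\it On $\ell$-adic sheaves on Shimura varieties and
their higher direct images in the Baily--Borel compactification}, Math.\
Ann.~292 (1992).

\bibitem[Pr]{Pr} D.~Prasad, {\it Trilinear forms for representations of
$\GL(2)$ and local $\epsilon$-factors}, Compositio Math.~75 (1990).

\bibitem[Ri]{Ri} K.~Ribet, {\it Galois representations attached to eigenforms
with Nebentypus}, Lect.\ Notes Math.~601 (1977).

\bibitem[Sl1]{Sl1} A.J.~Scholl, {\it Motives for modular forms}, Invent.\
Math.~100 (1990).

\bibitem[Sl2]{Sl2} A.J.~Scholl, {\it Height pairings and special values of
$L$-functions}, Proc.\ Symp.\ Pure Math.~55, Part~1 (1994).

\bibitem[Sz1]{Sz1} P.~Scholze, {\it \'Etale cohomology of diamonds},
arXiv:1709.07343.

\bibitem[Sz2]{Sz2} P.~Scholze, {\it Geometrization of the local Langlands
correspondence, motivically}, preprint (2025).

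\bibitem[SU]{SU} C.~Skinner, E.~Urban, {\it Vanishing of $L$-functions and
ranks of Selmer groups}, Proc.\ ICM 2006, Vol.~II.

\bibitem[V]{V} D.~Vogan, {\it Representations of real reductive Lie groups},
Birkh\"auser (1981).

\bibitem[VZ]{VZ} D.~Vogan, G.~Zuckerman, {\it Unitary representations with
non-zero cohomology}, Compositio Math.~53 (1984).

\bibitem[W]{W} J.~Wildeshaus, {\it Mixed sheaves on Shimura varieties and their
higher direct images in toroidal compactifications}, J.~Algebraic Geom.~9
(2000).

\bibitem[YZZ]{YZZ} X.~Yuan, S.~Zhang, W.~Zhang, {\it Triple product $L$-series
and Gross--Kudla--Schoen cycles}, preprint.

\bibitem[ZhM]{ZhM} M.~Zhang, {\it A PEL-type Igusa stack and the $p$-adic
geometry of Shimura varieties}, arXiv:2309.05152.

\bibitem[ZhS]{ZhS} S.~Zhang, {\it Heights of Heegner cycles and derivatives of
$L$-series}, Invent.\ Math.~130 (1997).

\end{thebibliography}

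\end{document}
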